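# Elliptic units and generic matrices: a short proof of the equivariant Tamagawa number conjecture at negative integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the equivariant Tamagawa number conjecture at negative integers for abelian extensions of imaginary quadratic fields, at every prime. The Iwasawa main conjecture is not assumed. We prove it by twisting Galois cohomology with tame characters until its matrix is generic, and then applying Cramer's rule.

## 1. Introduction

Let $K$ be an imaginary quadratic field of discriminant $d_K$, and let $F/K$ be a finite abelian extension with group $G$.

**Theorem A.** *For every integer $j<0$ and every prime $p$, the local equivariant Tamagawa number conjecture at $p$ holds for the motive $h^0(\operatorname{Spec}F)(j)$ and the order $\mathbb Z[G]$.*

**Previous results.** Johnson-Leung [JL] proved this for primes $p\nmid6$ that split in $K$. She descends, character by character, from the equivariant main conjecture of [JLK]. That result rests on the Kolyvagin–Rubin method [Ru] and on Gillard's theorem that a $\mu$-invariant vanishes.

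Bullach and Burns [BB] treat all $p>3$, and also $j=0$, which is not considered here. They develop a general theory of Kolyvagin systems and higher-rank Stark systems over Gorenstein rings, and remark that they know no approach avoiding the higher-rank theory.

**What is new.** The main point is the proof of the equivariant divisibility in §3. It uses no Kolyvagin derivatives, Kolyvagin or Stark systems, structure theory of Iwasawa modules, or $\mu$-invariants. Height-one primes containing $p$ need no separate treatment. The proof therefore also covers $p=2,3$, which the results above exclude. The passage to negative integers (§5) uses one motivic element and one base change, with no analysis of conductors.

**What is quoted.** Besides standard algebra and algebraic number theory, we use:

- general facts on Galois cohomology, including duality and the theorems of Borel and Soulé needed to state the conjecture;
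- the classical properties (U1)–(U3) of elliptic units;
- the realisations (E1), (E2) of Beilinson's Eisenstein class on $Y_1(N)$, versions of which are also inputs to [JL].

No result of [JL], [JLK], [Ru] or [BB] is used.

**Credit for ideas.** The limit argument in §3 is Taylor–Wiles patching [TW]; Sweeting [Sw] has patched Euler systems in another setting. Lemma 2 is a reciprocity law of Rédei–Massey type (compare [Mo]). The last step of §3 is a case of the Hilbert–Burch theorem. The use of the class number formula in §4 follows [Ru, HK, JLK]. The motivic element in §5 is Deninger's [De], and descent by base change of determinants is due to Kato.

### The conjecture in explicit form

Fix $\bar K\subset\mathbb C$, and use $\zeta_{p^n}=e^{2\pi i/p^n}$ as a basis of $\mu_{p^n}$. Put $k=-j\ge1$. Choose $N\ge5$, divisible by $pd_K$, such that $F$ lies in the ray class field $K(N)$. Let $S$ be the set of primes dividing $N$. For $\sigma\in G$, let $\zeta_S(s,\sigma)$ be the partial zeta function formed with ideals prime to $S$.

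The lattice $Y=H^0(\operatorname{Spec}F(\mathbb C),\mathbb Z(-k))^+$ is $\mathbb Z[G]$-free on $(2\pi i)^{-k}\iota+(-2\pi i)^{-k}\bar\iota$, where $\iota$ is the fixed embedding. Pairing this basis with the regulator gives
$$\rho=2(2\pi i)^{-k}\operatorname{reg}_\iota:\ H^1_{\mathcal M}(F,\mathbb Q(k+1))=K_{2k+1}(F)\otimes\mathbb Q\longrightarrow\mathbb R .$$
Here $\operatorname{reg}_\iota$ takes values in $\mathbb C/\mathbb R(k+1)=\mathbb R(k)$. It has Beilinson's normalisation, as in the general conjecture [BF]. Borel's normalisation differs by a factor of 2, which matters only at $p=2$.

Put $C_k=R\Gamma(\mathcal O_{F,S},\mathbb Z_p(k+1))$. By Soulé's theorem, $C_k\otimes\mathbb Q_p$ has cohomology only in degree 1, where it is free of rank one over $\mathbb Q_p[G]$. Thus $\det^{-1}_{\mathbb Z_p[G]}C_k$ is a lattice in $H^1(C_k)\otimes\mathbb Q_p$. Artin–Verdier duality gives a triangle
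$$C_k\to R\Gamma_c(\mathcal O_{F,S},\mathbb Z_p(-k))^*[-3]\to (Y\otimes\mathbb Z_p)^*[-2].$$
Dualise the conjecture of [BF, Fl, JL] and trivialise $Y$ by the basis above. The $p$-adic comparison map becomes the étale realisation multiplied by the Euler factors at $S$, and these factors replace the $L$-function by its $S$-truncation. So Theorem A asserts that there is $\xi\in H^1_{\mathcal M}(F,\mathbb Q(k+1))$ such that:

**(a)** $\rho(\sigma\xi)=\pm\zeta_S'(-k,\sigma)$ for all $\sigma\in G$, with a sign independent of $\sigma$;

**(b)** the étale realisation $\xi_{\text{ét}}$ is a basis of $\det^{-1}_{\mathbb Z_p[G]}C_k$.

## 2. Elliptic units and the determinant

In §§2–4, $\mathfrak f$ is any nonzero ideal of $\mathcal O_K$, and $S$ is the set of primes dividing $\mathfrak fp$. Let $G_S$ be the Galois group of the maximal extension of $K$ unramified outside $S$. Put
$$\mathcal G=\operatorname{Gal}(K(\mathfrak fp^\infty)/K),\qquad \Lambda=\mathbb Z_p[[\mathcal G]].$$
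We add a subscript $\mathfrak f$ when needed. The group $\mathcal G$ is the product of $\mathbb Z_p^2$ and a finite group. So $\Lambda$ is a finite product of reduced Cohen–Macaulay local rings of dimension 3. By class field theory, the decomposition group $\mathcal G_v$ is infinite for every finite prime $v$, and open if $v\mid p$.

Let $\varepsilon$ be the cyclotomic character, $[g]$ the image of $g\in G_K$ in $\mathcal G$, and $\sigma_{\mathfrak a}$ the Artin symbol. Let $T$ be $\Lambda$ with $g$ acting by $\varepsilon(g)[g]^{-1}$, and put $C=R\Gamma(G_S,T)$. The following facts are standard ([FK, §1.6], [NSW, Ch. VIII]). They also hold for $p=2$, since $K$ has no real place.

**(G1)** $C$ is perfect, of amplitude $[0,2]$ and Euler characteristic $-1$. Its formation commutes with derived change of coefficients.

**(G2)** For a finite set $Q$ of primes outside $S$, the cone of $C\to R\Gamma(G_{S\cup Q},T)$ is $\bigoplus_{q\in Q}[\Lambda\xrightarrow{1-\sigma_q^{-1}}\Lambda]$, in degrees 1 and 2.

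**(G3)** Let $L\subset K(\mathfrak fp^\infty)$ be finite over $K$, and put $C_L=C\otimes^{\mathbb L}\mathbb Z_p[\operatorname{Gal}(L/K)]$. Then $H^0(C_L)=0$, $H^1(C_L)=U_L\otimes\mathbb Z_p$, and there is an exact sequence
$$0\to \operatorname{Pic}(\mathcal O_{L,S})\otimes\mathbb Z_p\to H^2(C_L)\xrightarrow{\operatorname{inv}}X_L\otimes\mathbb Z_p\to0.$$
Here $U_L=\mathcal O_{L,S}^\times$, and $X_L$ is the group of integral combinations of primes above $S$ with coefficient sum zero.

Let $\mathfrak a\ne\mathcal O_K$ be prime to $6p\mathfrak f$. Let ${}_{\mathfrak a}\theta_E$ be Kato's function with divisor $\mathrm N\mathfrak a\,(0)-E[\mathfrak a]$. For large $n$, the numbers ${}_{\mathfrak a}\theta_{\mathbb C/\mathfrak fp^n}(1)$ are norm-compatible $S$-units of $K(\mathfrak fp^n)$. They define a class $z_{\mathfrak a}\in H^1(C)$ and, by taking norms, elements $z_{\mathfrak a,L}\in U_L$. Put $\delta_{\mathfrak a}=\mathrm N\mathfrak a-\sigma_{\mathfrak a}$. We use three properties ([Ka, §15], [dS, Ch. II]).

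**(U1)** $\delta_{\mathfrak b}z_{\mathfrak a}=\delta_{\mathfrak a}z_{\mathfrak b}$.

**(U2)** If $\mathfrak f'\mid\mathfrak f$, the norm of $z_{\mathfrak a,\mathfrak f}$ is $\prod_{v\mid\mathfrak f,\ v\nmid\mathfrak f'p}(1-\sigma_v^{-1})\,z_{\mathfrak a,\mathfrak f'}$.

**(U3)** (Kronecker's limit formula.) In $\mathbb R[\operatorname{Gal}(L/K)]$,
$$-\sum_\sigma\log|\sigma z_{\mathfrak a,L}|^2\,\sigma^{-1}=\delta_{\mathfrak a}\sum_\sigma\zeta_S'(0,\sigma)\,\sigma^{-1}.$$

For a prime $\mathfrak p$ of $\Lambda$ with residue field $\kappa(\mathfrak p)$, write $H^i(\mathfrak p)=H^i(C\otimes^{\mathbb L}\kappa(\mathfrak p))$. Suppose $H^0(\mathfrak p)=0$. By Chebotarev's theorem some $\delta_{\mathfrak a}$ lies outside $\mathfrak p$. Then
$$z=\delta_{\mathfrak a}^{-1}z_{\mathfrak a}\in H^1(C_{\mathfrak p})$$
is defined, and is independent of $\mathfrak a$ by (U1). Moreover, with $d=\dim H^2(\mathfrak p)$,
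$$C_{\mathfrak p}\simeq[\Lambda_{\mathfrak p}^{d+1}\xrightarrow{A}\Lambda_{\mathfrak p}^{d}]\quad\text{in degrees 1 and 2.}\tag{1}$$
Call $\mathfrak p$ *good* if $H^0(\mathfrak p)=H^2(\mathfrak p)=0$, that is, if $C_{\mathfrak p}\simeq\Lambda_{\mathfrak p}[-1]$. A prime contained in a good prime is good.

**Lemma 1.** *The kernel of a finite-order character that is nontrivial on $\mathcal G_v$ for all $v\in S$ is good. So are the minimal primes of $\Lambda$ and of its quotient $\mathbb Z_p[[\operatorname{Gal}(K(\mu_{p^\infty})/K)]]$.*

*Proof.* The first claim follows from (G3). Each minimal prime in the second claim is killed by a finite-order character. Twisting by a character of the cyclotomic $\mathbb Z_p$-extension preserves this property. A twist of large enough order is nontrivial on every $\mathcal G_v$ with $v\in S$. ∎

Let $\mathbf b$ be a basis of $\mathcal L=\det_\Lambda^{-1}C$. At a good prime, $\mathcal L_{\mathfrak p}=H^1(C_{\mathfrak p})$. By Lemma 1 we can therefore write
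$$z=\lambda\mathbf b$$
with $\lambda$ in the total ring of fractions of $\Lambda$.

**Theorem B (equivariant main conjecture).** *For every $p$ and $\mathfrak f$, we have $\lambda\in\Lambda^\times$.*

For a $d\times(d+1)$ matrix $A$, let $\Delta(A)=(\Delta_0,\dots,\Delta_d)\in\ker A$ be its vector of signed maximal minors. When $A$ is surjective, the canonical isomorphism from the inverse determinant of (1) to $\ker A$ sends the standard basis to $\pm\Delta(A)$. Apply this over the total ring of fractions. For any presentation (1), we obtain
$$\mathcal L_{\mathfrak p}=\Lambda_{\mathfrak p}\,\Delta(A).\tag{2}$$

## 3. The element $\lambda$ is integral

Since $\Lambda$ is Cohen–Macaulay, it suffices to show that $\lambda\in\Lambda_{\mathfrak p}$ for each prime $\mathfrak p$ of height one. By (2), we must show that $z$ is a multiple of $\Delta(A)$. For a generic matrix, every vector in the kernel is such a multiple. We shall deform $A$ to a generic matrix, and use (U2) to deform $z$ along with it.

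Put $D=\Lambda/\mathfrak p$. This is a two-dimensional local domain, with maximal ideal $\mathfrak m$ and fraction field $\kappa$. Let $\phi:G_K\to D^\times$ be the character $g\mapsto[g]$, and put $\psi=\varepsilon\phi^{-1}$.

### Step 1. Reductions

We may assume the following.

(i) The characters $1,\phi,\psi$ are distinct.

(ii) $\phi(\mathcal G_v)\neq1$ for every $v\in S$.

(iii) There is $g_0\in G_K$ with $\varepsilon(g_0)=1$ in $\mathbb Z_p^\times$ and $\phi(g_0)\ne1$.

Indeed, $D/pD$ is infinite. So $\phi$ and $\phi^2$ have infinite image modulo $p$, whereas $\varepsilon$ has finite image modulo $p$. This gives (i), and gives (ii) for $v\mid p$. In particular $H^0(\mathfrak p)=0$.

Suppose $\phi(\mathcal G_v)=1$ for some $v\in S$ with $v\nmid p$. Then $p\notin\mathfrak p$, because $\mathbb F_p[[\mathcal G/\mathcal G_v]]$ has dimension at most 1. Let $\mathfrak f'$ be the prime-to-$v$ part of $\mathfrak f$. The kernel of $\mathcal G_{\mathfrak f}\to\mathcal G_{\mathfrak f'}$ is the finite inertia group at $v$. The sum of its elements lies outside $\mathfrak p$ and annihilates the kernel of $\Lambda_{\mathfrak f}\to\Lambda_{\mathfrak f'}$. Hence the two rings have the same localisation at $\mathfrak p$. By (U2) and (G2), passing from $\mathfrak f'$ to $\mathfrak f$ multiplies both $z$ and $\mathcal L_{\mathfrak p}$ by $1-\sigma_v^{-1}$. So we may replace $\mathfrak f$ by $\mathfrak f'$. Repeating this gives (ii).

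If $\mathfrak p$ is good, there is nothing to prove. So assume $d=\dim H^2(\mathfrak p)\geq1$. If (iii) failed, $\mathfrak p$ would be a minimal prime of the two-dimensional ring $\mathbb Z_p[[\operatorname{Gal}(K(\mu_{p^\infty})/K)]]$, contrary to Lemma 1.

Fix $\mathfrak a$ with $\delta_{\mathfrak a}\notin\mathfrak p$.

### Step 2. A basis of the space of matrices

Let $V$ and $W$ be $D$ with the actions $\psi$ and $\phi$, so that $V\otimes W=D(1)$. Choose cocycles $u_0,\dots,u_d:G_S\to V$ giving a basis of $H^1(\mathfrak p)=H^1(G_S,V)\otimes\kappa$.

By (ii), $H^0(K_v,W)=0$ for $v\in S$. Poitou–Tate duality therefore identifies the dual of $H^2(\mathfrak p)$ with
$$\ker\Big(H^1(G_S,W)\to\bigoplus_{v\in S}H^1(K_v,W)\Big)\otimes\kappa .$$
Choose cocycles $w_1,\dots,w_d:G_S\to W$, locally trivial at $S$, giving a basis of this space. After multiplying by $\phi(g_0)-1$ and subtracting coboundaries, we may assume $w_b(g_0)=0$ for all $b$.

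On $G_\infty=\ker(G_K\to\mathcal G)$ these $2d+1$ cocycles are homomorphisms. We claim that they are linearly independent over $\kappa$ there. Conjugation acts on the $u_a$ through $\psi$ and on the $w_b$ through $\phi\neq\psi$, so the two families may be treated separately. Suppose a combination $u$ of the $u_a$ vanishes on $G_\infty$. It is then a cocycle on the abelian group $\mathcal G$, so
$$(\psi(h)-1)u(g)=(\psi(g)-1)u(h)\quad\text{for all }g,h.$$
As $\psi\ne1$, this makes $u$ a coboundary over $\kappa$, and the combination is trivial. The same argument applies to the $w_b$.

Thus the vectors $\big((u_a(g))_a,(w_b(g))_b\big)$ with $g\in G_\infty$ span $\kappa^{d+1}\oplus\kappa^d$. By bilinearity, the matrices
$$B(g,h)=\big(u_a(h)w_b(g)-u_a(g)w_b(h)\big)_{b,a},\qquad g,h\in G_\infty,$$
span the space of $d\times(d+1)$ matrices over $\kappa$. Put $r=d(d+1)$, and choose a basis $B_i=B(g_i,h_i)$, $1\le i\le r$.

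### Step 3. Auxiliary characters

Write $D_n=D/\mathfrak m^n$ and $V_n=V\otimes D_n$.

**Lemma 2.** *For every $n$ there are a set $Q$ of $2r$ primes not dividing $\mathfrak a\mathfrak fp$, and characters $\chi_1,\dots,\chi_r:G_K\to\mathbb Z/p^n$ unramified outside $Q$, with these properties.*

1. *$\phi(\sigma_q)=\phi(g_0)$ in $D_n$ for all $q\in Q$.*
2. *Let $m\le n$ and $t_1,\dots,t_r\in D_m$. If $(\sum_i t_i\chi_i)\cup u_a=0$ in $H^2(G_{S\cup Q},V_m)$ for all $a$, then $\sum_it_iB_i=0$ over $D_m$.*

*Proof.* The class $u_a\cup w_b\in H^2(K,D_n(1))$ is locally trivial everywhere: at primes in $S$ the class $w_b$ is trivial, and elsewhere both factors are unramified. By the Hasse principle for the Brauer group, $u_a\cup w_b=d\eta_{ab}$ for a continuous cochain $\eta_{ab}$. Explicitly,
$$\eta_{ab}(gh)=\eta_{ab}(g)+g\eta_{ab}(h)-u_a(g)\cdot gw_b(h).$$
Choose a finite set $S'\supset S$ such that all $\eta_{ab}$ factor through $G_{S'}$.

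Put $s_i=g_ih_ig_i^{-1}h_i^{-1}$. Every cocycle with values in $V$, $W$ or $\mu_{p^n}$ vanishes at $s_i$. Hence $\eta_{ab}(s_ig)=\eta_{ab}(s_i)+\eta_{ab}(g)$ for all $g$. Taking $g=g_0$ and $g=h_ig_i$ gives
$$\eta_{ab}(s_ig_0)-\eta_{ab}(g_0)=\eta_{ab}(g_ih_i)-\eta_{ab}(h_ig_i)=(B_i)_{ba}.\tag{3}$$

There are only finitely many cocycles $G_{S'}\to\mu_{p^n}$. Take a finite quotient of $G_{S'}$ through which they all factor, along with the $\eta_{ab}$, $\varepsilon\bmod p^n$, and $\phi,w_b\bmod\mathfrak m^n$. By Chebotarev's theorem, choose distinct primes $q_i,q_i'\notin S'$ prime to $\mathfrak a$, and places above them, whose Frobenius elements in this quotient are $g_0$ and $s_ig_0$ respectively. Let $Q$ be the set of these primes.

Property 1 then holds. Also, for $q\in Q$, we have $\mu_{p^n}\subset K_q$, and every $w_b\bmod\mathfrak m^n$ vanishes identically on $G_{K_q}$.

Every cocycle $y:G_{S'}\to\mu_{p^n}$ satisfies $y(\mathrm{Fr}_{q_i'})=y(\mathrm{Fr}_{q_i})$. By Poitou–Tate duality there is therefore a character $\chi_i:G_K\to\mathbb Z/p^n$, locally trivial at $S'$ and unramified outside $\{q_i,q_i'\}$, such that
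$$\operatorname{inv}_{q_i}(\chi_i\cup y)=-y(\mathrm{Fr}_{q_i}),\qquad \operatorname{inv}_{q_i'}(\chi_i\cup y)=y(\mathrm{Fr}_{q_i'})\tag{4}$$
for all unramified local classes $y$ with values in $\mu_{p^n}$. By linearity, (4) also holds for values in $D_m(1)$.

To prove property 2, fix $a$ and $b$, and put $\chi=\sum t_i\chi_i$. Write $\chi\cup u_a=du'$, with $u'$ a cochain on $G_{S\cup Q}$. Then
$$u'\cup w_b+\chi\cup\eta_{ab}$$
is a 2-cocycle with values in $D_m(1)$. We compute its local invariants.

- Outside $S'\cup Q$ it is unramified, so its invariant is zero.
- At $v\in S'$, $\chi$ vanishes, so $u'$ is locally a cocycle and the class is $u'\cup w_b$. This is zero: $w_b$ is locally trivial if $v\in S$, and otherwise both factors are unramified.
- At $q\in Q$, $w_b$ vanishes, so $\eta_{ab}$ is locally an unramified cocycle and the class is $\chi\cup\eta_{ab}$.

By (3) and (4), the invariants add up to $\sum_it_i(B_i)_{ba}$. By global reciprocity this sum is zero. ∎

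### Step 4. Passing to the limit

Let $R$ be the local factor of $\Lambda$ of which $D$ is a quotient. Represent $C\otimes R$ by a finite free complex $C_R$, and represent $z_{\mathfrak a}$ by a cocycle $c_R$. Write $x=(x_1,\dots,x_r)$ and
$$R_n=R[[x]]/\big((1+x_i)^{p^n}-1\big)_{1\le i\le r}.$$
For each $n$, take $Q$ and $\chi_i$ from Lemma 2, and put $\mathfrak q=\prod_{q\in Q}q$. The $\chi_i$ are tamely ramified, so their conductors divide $\mathfrak q$. Hence $g\mapsto[g]\prod_i(1+x_i)^{\chi_i(g)}$ defines a ring map $\Lambda_{\mathfrak{fq}}\to R_n$.

Let $C_n$ be a minimal free complex representing $C_{\mathfrak{fq}}\otimes^{\mathbb L}R_n$, and let $c_n$ be a cocycle representing the image of $z_{\mathfrak a,\mathfrak{fq}}$. Inflation gives a chain map $f_n:C_R\to C_n/(x)$. Put $P_n=\prod_{q\in Q}(1-\sigma_q^{-1})\in R$. By (G2) and (U2):

- the ranks of the terms of $C_n$ are bounded independently of $n$;
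- multiplication by $P_n$ on the cone of $f_n$ is null-homotopic;
- $c_n|_{x=0}-P_nf_n(c_R)$ is a coboundary.

These data, including the homotopy and the bounding cochain, are matrices of bounded size. Lift their entries to the compact ring $R[[x]]$. Along a subsequence the sizes are constant and all entries converge. The ideals defining the $R_n$ tend to zero. So the limits form a finite free complex $C_\infty$ over $R[[x]]$, with a cocycle $c$, a chain map $f$ and an element $P\in R$ satisfying the same relations.

By Lemma 2(1), the image of $P$ in $D$ is $(1-\phi(g_0)^{-1})^{2r}\ne0$. Thus, after localising at $\mathfrak p$, the map $f$ identifies $C_\infty/(x)$ with $C_{\mathfrak p}$, and identifies $c|_{x=0}$ with a unit multiple of $z$.

Write the differential of $C_\infty$ as $\partial_0+\sum x_i\partial_i+\cdots$. Each $\partial_i$ induces a map $\beta_i:H^1(\mathfrak p)\to H^2(\mathfrak p)$.

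**Claim.** *The maps $\beta_1,\dots,\beta_r$ are linearly independent over $\kappa$.*

Suppose $\sum t_i\beta_i=0$. Represent $u_a$ by a cocycle $\tilde u_a$ of $C_R\otimes D$. After clearing denominators, the $t_i$ lie in $D$, and each $\sum_i t_i\partial_if(\tilde u_a)$ is a coboundary in $C_\infty/(x)\otimes D$.

Fix $m$. For large $n$ in the subsequence, the same relation holds for $C_n$ and $f_n$ modulo $\mathfrak m^m$. Over $D_m[x]/(x)^2$, the Galois action defining $C_n$ is $\psi\cdot(1-\sum\chi_ix_i)$. The $\partial_i$ compute the connecting homomorphism of this first-order deformation, so $\partial_i$ induces cup product with $-\chi_i$. Lemma 2(2) now gives $\sum t_iB_i\equiv0\pmod{\mathfrak m^m}$. As $m$ is arbitrary and the $B_i$ are independent, all $t_i$ vanish. This proves the claim.

### Step 5. Cramer's rule

Put $\mathcal R=\Lambda_{\mathfrak p}[[x]]$, a local ring with residue field $\kappa$. The minimal model of $C_\infty\otimes\mathcal R$ has the form
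$$[\mathcal R^{d+1}\xrightarrow{A}\mathcal R^d],$$
and $c$ becomes a vector $(c^0,\dots,c^d)\in\ker A$.

Modulo $\mathfrak p$, the matrix $A$ has constant term zero and linear term $\sum x_i\beta_i$. By the claim, its $r$ entries form a system of coordinates of $\kappa[[x]]$. In other words, $A\bmod\mathfrak p$ is the generic matrix.

Its minors $\Delta_0,\Delta_1$ are coprime polynomials in these coordinates, so they form a regular sequence in $\kappa[[x]]$. Since $\mathcal R$ is flat over $\Lambda_{\mathfrak p}$, they form a regular sequence in $\mathcal R$ [Ma, Corollary to Theorem 22.5].

Cramer's rule gives $\Delta_0c^a=\Delta_ac^0$ for all $a$. The case $a=1$ shows that $c^0=\mu\Delta_0$ for some $\mu\in\mathcal R$. Cancelling $\Delta_0$ then gives $c=\mu\Delta(A)$. Setting $x=0$ and using (2), we obtain $z\in\mathcal L_{\mathfrak p}$. Hence $\lambda\in\Lambda$. ∎

## 4. The element $\lambda$ is a unit

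Put $L'=K(\mathfrak fp)(\mu_{p^n})$ and $L=L'(\mu_{p^{n+1}})$. Take $n$ so large that $[L:L']=p$ and no prime above $S$ splits in $L/L'$. Let
$$Z=\mathbb Z[\operatorname{Gal}(L/K)]\Big/\Big(\sum_{g\in \operatorname{Gal}(L/L')}g\Big),\qquad \mathcal O=Z\otimes\mathbb Z_p,$$
and let $\operatorname{Nm}:\mathcal O\to\mathbb Z_p$ be the norm. The kernel of $\Lambda\to\mathcal O$ lies in the Jacobson radical, because $K(\mathfrak fp^\infty)/L'$ is pro-$p$. So it suffices to show that $\operatorname{Nm}(\lambda)$ is a unit.

The characters of $Z$ are those nontrivial on $\operatorname{Gal}(L/L')$. They are nontrivial on each $\mathcal G_v$ with $v\in S$. Hence their kernels are good, and their $S$-truncated $L$-functions have simple zeros at $0$.

Map each place of $L'$ to the sum of the places above it, weighted by local degrees. This is compatible with regulators and with restriction on Brauer groups. Write $h_L$ for the $S$-class number, and put
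$$\bar U=U_L/U_{L'},\qquad e=\frac{h_L}{h_{L'}}\,[X_L:X_{L'}].$$
We compute the index $I=[\bar U:Zz_{\mathfrak a,L}]$ in two ways.

*Analytically.* The map $u\mapsto-\sum_\sigma\log|\sigma u|^2\sigma^{-1}$ sends $\bar U$ onto a lattice in $Z\otimes\mathbb R$. Let $\operatorname{vol}(\bar U)$ be its covolume relative to $Z$, divided by $|\bar U_{\rm tors}|$. Define $\tilde X_L$ like $X_L$, but including the infinite places. There is an exact sequence
$$0\to X_L/X_{L'}\to\tilde X_L/\tilde X_{L'}\to Z\to0.$$
Dividing the $S$-class number formula for $L$ by that for $L'$ therefore gives
$$\prod_\chi|L_S'(\chi,0)|=e\operatorname{vol}(\bar U),$$
where $\chi$ runs over the characters of $Z$. By (U3),
$$I\operatorname{vol}(\bar U)=|\operatorname{Nm}(\delta_{\mathfrak a})|\prod_\chi|L_S'(\chi,0)|.$$
Thus $I/e=|\operatorname{Nm}(\delta_{\mathfrak a})|$, which is nonzero.

*Algebraically.* The complex $C_{\mathcal O}=C\otimes^{\mathbb L}\mathcal O$ is the cone of the restriction map $C_{L'}\to C_L$. By (G3), $H^0(C_{\mathcal O})=0$, and there is an exact sequence
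$$0\to\bar U\otimes\mathbb Z_p\to H^1(C_{\mathcal O})\to H^2(C_{L'})\xrightarrow{\rm res} H^2(C_L)\to H^2(C_{\mathcal O})\to0.$$
Write $\sim$ for equality up to a $p$-adic unit. Again by (G3), $|\operatorname{coker}({\rm res})|/|\ker({\rm res})|\sim e$. Therefore
$$\frac Ie\sim\frac{[H^1(C_{\mathcal O}):\mathcal Oz_{\mathfrak a}]}{|H^2(C_{\mathcal O})|}\sim\operatorname{Nm}(\delta_{\mathfrak a}\lambda).$$
For the last step, the middle term is the Euler characteristic of the cone of $z_{\mathfrak a}:\mathcal O[-1]\to C_{\mathcal O}$. The Euler characteristic of a perfect complex with finite cohomology is the norm of its determinant, and $z_{\mathfrak a}=\delta_{\mathfrak a}\lambda\mathbf b$.

Comparing the two computations gives $\operatorname{Nm}(\lambda)\sim1$. This proves Theorem B. ∎

## 5. Proof of Theorem A

Return to the notation of §1, and take $\mathfrak f=(N)$.

### The Eisenstein class

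Let $\mathcal H$ be the relative first homology of the universal elliptic curve over $Y_1(N)$. Let $\operatorname{TSym}^{2k}\mathcal H\subset\mathcal H^{\otimes2k}$ denote the symmetric tensors. We use Beilinson's class
$$\operatorname{Eis}\in H^1_{\mathcal M}(Y_1(N),\operatorname{TSym}^{2k}\mathcal H(1)),$$
normalised as in [KLZ1, Theorem 4.1.1]. Its realisations are as follows. All signs $\pm$ below depend only on $k$ and on conventions.

**(E1)** ([Ki, Theorem 4.7.1]; see [KLZ2, §§1.4, 4] for this normalisation.) Let $c>1$ with $c\equiv1\bmod 6N$. At a point $(E,t)$ of $Y_1(N)$,
$$(c^2-c^{-2k})\operatorname{Eis}_{\text{ét}}(E,t)=\pm\varprojlim_n\sum_{p^nt_n=t}{}_c\theta_E(t_n)\otimes(Nt_n)^{\otimes2k}.$$
Units stand for their Kummer classes, and the sum means corestriction from the scheme of points $t_n$.

**(E2)** ([KLZ1, Propositions 4.3.3 and 4.4.1].) On $(\mathbb C/(\mathbb Z\tau+\mathbb Z),1/N)$, let $e_\tau,e_1$ be the homology basis, and put $\mathbf v(\tau)=e_\tau-\tau e_1$. The de Rham realisation is
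$$\omega=\pm\frac{N^{2k}(2k+1)!}{(2\pi i)^{2k+1}}\sum_{(m,n)\ne(0,0)}\frac{\cos(2\pi m/N)}{(m\tau+n)^{2k+2}}\,\mathbf v(\tau)^{\otimes2k}\,d\tau .$$
The regulator at a point is the value there of the smooth section $\alpha$ of $\operatorname{TSym}^{2k}\mathcal H_{\mathbb R}$ with $d\alpha=\operatorname{Re}\omega$. This section is unique, since there are no monodromy invariants.

### The motivic element

Let $(E,t)$ be the canonical CM pair over $K(N)$, whose complex points are $(\mathbb C/\mathcal O_K,1/N)$ [Ka, §15.3]. The Weil pairing gives a morphism of motives
$$\nu:h_1(E)^{\otimes2}\to\mathbb Q(1),\qquad x\otimes x'\mapsto\tfrac12\langle x,\sqrt{d_K}\,x'\rangle .$$
For the appropriate sign of $\sqrt{d_K}$, on any conjugate $\mathbb C/\Omega$ of $E$ over $K$ we have
$$\nu(x\otimes x)=2\pi i\,a|x|^2\quad(x\in\Omega),\qquad a=\operatorname{covol}(\mathcal O_K)/\operatorname{covol}(\Omega).\tag{5}$$
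Define
$$\xi_N=\nu^{\otimes k}\operatorname{Eis}(E,t)\in H^1_{\mathcal M}(K(N),\mathbb Q(k+1)),$$
and let $\xi$ be its norm to $F$.

### Proof of (a)

Summing over the fibres of $\operatorname{Gal}(K(N)/K)\to G$ reduces (a) to the same statement for $\xi_N$.

We first find $\alpha$. Each term of $\omega$ has the form $ig(\tau)\,d\tau$, where $g$ is a real rational function with a rational primitive. Its real part is the differential of $\frac i2\int_{\bar\tau}^{\tau}g(u)\,du$. Put $\gamma=m\tau+n$, $y=\operatorname{Im}\tau$ and $\mathbf v=\mathbf v(\tau)$, and substitute
$$\frac{\mathbf v(u)}{mu+n}=s\frac{\mathbf v}{\gamma}+(1-s)\frac{\bar{\mathbf v}}{\bar\gamma},\qquad \frac{du}{(mu+n)^2}=\frac{2iy}{|\gamma|^2}\,ds .$$
This gives
$$\alpha(\tau)=\pm\frac{N^{2k}(2k+1)!\,y}{(2\pi)^{2k+1}}\sum_{\gamma\neq0}\frac{\cos(2\pi m/N)}{|\gamma|^2}\int_0^1\Big(s\frac{\mathbf v}{\gamma}+(1-s)\frac{\bar{\mathbf v}}{\bar\gamma}\Big)^{\otimes2k}ds .$$
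Indeed, this series converges locally uniformly with its derivatives, and it is real and $\Gamma_1(N)$-invariant. So it is the section in (E2).

Let $\sigma=\sigma_{\mathfrak b}$, with $\mathfrak b$ integral and prime to $N$. By the main theorem of complex multiplication, $(E,t)^\sigma\cong(\mathbb C/N\mathfrak b^{-1},1)$. Write this pair as $(\mathbb C/\Omega,1/N)$ with $\Omega=\mathbb Z\tau+\mathbb Z$. Extending (5) complex-linearly gives
$$\nu\big((A\mathbf v+B\bar{\mathbf v})^{\otimes2}\big)=2\pi i\cdot4ay^2AB\qquad(A,B\in\mathbb C).$$
Since $\int_0^1s^k(1-s)^k\,ds=k!^2/(2k+1)!$, we obtain
$$\rho(\sigma\xi_N)=\pm(aN^2)^k\,k!^2\Big(\frac y\pi\Big)^{2k+1}\sum_{\gamma\ne0}\frac{\cos(2\pi m/N)}{|\gamma|^{2k+2}}.\tag{6}$$

The integral ideals in the ray class of $\mathfrak b$ are the $x\mathfrak b$ with $x\in1+N\mathfrak b^{-1}$, each occurring once. Hence
$$\zeta_S(s,\sigma)=(aN^2)^{-s}\sum_{\gamma\in\Omega}|\gamma+1/N|^{-2s}.$$
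Epstein's functional equation reads
$$\Gamma(s)\sum_{\gamma}|\gamma+1/N|^{-2s}=\Big(\frac y\pi\Big)^{1-2s}\Gamma(1-s)\sum_{\gamma\ne0}\frac{\cos(2\pi m/N)}{|\gamma|^{2-2s}}.$$
The residue of $\Gamma(s)$ at $-k$ is $(-1)^k/k!$. So the right side of (6) is $\pm\zeta_S'(-k,\sigma)$, which proves (a).

### Proof of (b)

Consider the ring map
$$\operatorname{tw}:\Lambda\to\mathbb Z_p[G],\qquad[g]\mapsto\varepsilon(g)^{-k}\,g|_F .$$
By (G1) and Shapiro's lemma, $C\otimes^{\mathbb L}_{\Lambda,\operatorname{tw}}\mathbb Z_p[G]=C_k$. The induced map on $H^1$ sends a norm-compatible sequence of units $(u_n)$ to
$$\varprojlim_n\operatorname{cor}_{K(Np^n)/F}\big(u_n\otimes\zeta_{p^n}^{\otimes k}\big).$$

Because $p\mid N$, the group $\operatorname{Gal}(K(Np^n)/K(N))$ permutes the points $t_n$ in (E1) simply transitively. So the sum in (E1) is the corestriction of the single term with $t_n=1/(Np^n)$. For this point, ${}_c\theta_E(t_n)$ is the $n$-th component of $z_{(c)}$. By (5), the integral pairing $2\nu$ sends $(Nt_n)^{\otimes2}$ to $\zeta_{p^n}^2$.

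Apply $(2\nu)^{\otimes k}$ to (E1), take the norm to $F$, and divide by $2^k$. We get
$$(c^2-c^{-2k})\,\xi_{\text{ét}}=\pm\operatorname{tw}(z_{(c)}).$$
Also $\operatorname{tw}(\delta_{(c)})=c^2-c^{-2k}\neq0$, because $\sigma_{(c)}$ is trivial on $K(N)$ and $\varepsilon(\sigma_{(c)})=c^2$.

By Soulé's theorem, the kernel of $\chi\circ\operatorname{tw}$ is good for every character $\chi$ of $G$. So the identity $z_{(c)}=\delta_{(c)}\lambda\mathbf b$ holds in the localisations at these primes, and specialises to
$$\xi_{\text{ét}}=\pm\operatorname{tw}(\lambda)\,(\mathbf b\otimes1).$$
Determinants commute with base change, so $\mathbf b\otimes1$ is a basis of $\det^{-1}_{\mathbb Z_p[G]}C_k$. By Theorem B, $\operatorname{tw}(\lambda)$ is a unit. This proves (b), and with it Theorem A. ∎

## References

[BB] D. Bullach, D. Burns, *On Euler systems and Nekovář–Selmer complexes*, arXiv:2509.13894.

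[BF] D. Burns, M. Flach, *Tamagawa numbers for motives with (non-commutative) coefficients*, Doc. Math. 6 (2001).

[De] C. Deninger, *Higher regulators and Hecke L-series of imaginary quadratic fields II*, Ann. of Math. 132 (1990).

[dS] E. de Shalit, *Iwasawa theory of elliptic curves with complex multiplication*, Academic Press, 1987.

[FK] T. Fukaya, K. Kato, *A formulation of conjectures on p-adic zeta functions in noncommutative Iwasawa theory*, Proc. St. Petersburg Math. Soc. XII (2006).

[Fl] M. Flach, *The equivariant Tamagawa number conjecture: a survey*, Contemp. Math. 358 (2004).

[HK] A. Huber, G. Kings, *Bloch–Kato conjecture and main conjecture of Iwasawa theory for Dirichlet characters*, Duke Math. J. 119 (2003).

[JL] J. Johnson-Leung, *The local equivariant Tamagawa number conjecture for almost abelian extensions*, arXiv, July 2013.

[JLK] J. Johnson-Leung, G. Kings, *On the equivariant main conjecture for imaginary quadratic fields*, J. reine angew. Math. 653 (2011); arXiv:0804.2828.

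[Ka] K. Kato, *p-adic Hodge theory and values of zeta functions of modular forms*, Astérisque 295 (2004).

[Ki] G. Kings, *Eisenstein classes, elliptic Soulé elements and the ℓ-adic elliptic polylogarithm*, LMS Lecture Note Ser. 418 (2015); arXiv:1304.7161.

[KLZ1] G. Kings, D. Loeffler, S. L. Zerbes, *Rankin–Eisenstein classes for modular forms*, Amer. J. Math. 142 (2020); arXiv:1501.03289.

[KLZ2] G. Kings, D. Loeffler, S. L. Zerbes, *Rankin–Eisenstein classes and explicit reciprocity laws*, Camb. J. Math. 5 (2017); arXiv:1503.02888.

[Ma] H. Matsumura, *Commutative ring theory*, Cambridge University Press, 1986.

[Mo] M. Morishita, *Milnor invariants and Massey products for prime numbers*, Compos. Math. 140 (2004).

[NSW] J. Neukirch, A. Schmidt, K. Wingberg, *Cohomology of number fields*, 2nd ed., Springer, 2008.

[Ru] K. Rubin, *The "main conjectures" of Iwasawa theory for imaginary quadratic fields*, Invent. Math. 103 (1991).

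[Sw] N. Sweeting, *Kolyvagin's conjecture and patched Euler systems in anticyclotomic Iwasawa theory*, arXiv:2012.11771.

[TW] R. Taylor, A. Wiles, *Ring-theoretic properties of certain Hecke algebras*, Ann. of Math. 141 (1995).
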